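\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fz}{\mathfrak z}
\newcommand{\cB}{\mathcal B}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\begin{center}
{\LARGE\bf Proper Fredholm actions on Hilbert space\\[3mm] are gauge actions}
\end{center}
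\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

Affine Kac-Moody algebras entered submanifold geometry through the gauge action of path groups on the Hilbert space of connections over an interval. These actions were studied by Palais, Terng, Pinkall and Thorbergsson (\cite{PT}, \cite{T1}, \cite{PiT}, \cite{T2}, \cite{TT}). They include the actions induced by the isotropy representations of affine Kac-Moody symmetric spaces \cite{HPTT}, and Heintze and Gro\ss{} classified the underlying involutions (\cite{H}, \cite{HG}).

Behind this work stands the converse question, whether the geometry forces the presence of loops. The model is Dadok's classification of polar representations \cite{D}. The closest results in infinite dimensions concern isoparametric submanifolds. In codimension at least two, the irreducible ones are homogeneous by Heintze and Liu \cite{HL2} and rigid by Gorodski and Heintze \cite{GH}. Weinl \cite{W} obtained partial classification results for homogeneous ones. These arguments depend on the affine Weyl group. As far as we know, there has been no classification in cohomogeneity one, and no structure theory for actions which are not polar.

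Our aim is to prove the converse without assuming polarity. We show that {\em every isometric proper Fredholm action of a connected Hilbert Lie group on a Hilbert space is the gauge action of a path group of a compact Lie group}, up to a finite dimensional factor and a factor contained in all orbits (Theorem \ref{main}). This reduces polar actions of every cohomogeneity to hyperpolar actions on compact Lie groups. It also shows that the compact manifolds arising from free actions of this kind are biquotients, which bears on a question of Petrunin \cite{P}.

The difficulty is that neither the interval nor the compact group is given. In section 3 we bound the density of focal points and turn this into a bound on spectral multiplicities. In sections 4 and 5 we construct current algebras in the Lie algebra and deduce that the linear part of the action is a direct integral of adjoint representations. In section 6 we show that the base of this integral is a finite union of intervals.

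Several ideas are borrowed. Lemma \ref{uniform} adapts the convexity argument of Cheeger and Gromoll \cite{CG}, and Theorem \ref{mult} is modelled on Voiculescu's estimate for absolutely continuous multiplicity \cite{V}. Inner ideals are used as by Kostrikin and Benkart (\cite{Be}, \cite{F}). The finitely supported weights in section 4 are familiar from bounded representations of current algebras \cite{JN}. Capelli identities and central polynomials are used in the spirit of Razmyslov \cite{R}, the decomposition of flows into curves goes back to Smirnov \cite{S}, and the use of rational homotopy follows Totaro \cite{To}.

\section{Proper Fredholm actions and path groups}

Let $V$ be a separable real Hilbert space and $G$ a connected Hilbert Lie group acting smoothly on $V$ by isometries. The action is {\em proper Fredholm} (PF) if $(g,x)\mapsto(gx,x)$ is proper and all orbit maps are Fredholm. Its kernel is compact, and we always divide it out. The orbits are closed submanifolds of finite codimension, and every point has a nearest point on every orbit (\cite{PT}, Chapters 5 and 7).

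We regard the Lie algebra $\g$ as an algebra of affine vector fields $X(x)=A_Xx+b_X$, where $A_X$ is bounded and skew and
\[
A_{[X,Y]}=[A_X,A_Y],\qquad b_{[X,Y]}=A_Xb_Y-A_Yb_X .
\]
Its topology is given by the norm $|X|=\|A_X\|+|b_X|$, and $b:\g\to V$ is Fredholm. The normal space at $x$ is $\nu_x=\g(x)^\perp$. A {\em submodule} is a closed subspace invariant under all $A_X$. On $\g_\C$ we put $X^*=-\bar X$, so that $A_{X^*}=A_X^*$.

The examples are as follows. Let $K$ be a compact simply connected Lie group with a biinvariant metric, $W$ a finite dimensional Euclidean space, and $H\subset K\times K\times\Iso(W)$ a closed connected subgroup. Both $K$ and $W$ may be trivial. The connected group
\[
P(K,H)=\{(g,a)\in H^1([0,1],K)\times\Iso(W)\mid (g(0),g(1),a)\in H\}
\]
acts on $L^2([0,1],\fk)\times W$ by $(g,a)(u,w)=(gug^{-1}-g'g^{-1},aw)$. Parallel transport $L^2([0,1],\fk)\to K$ is a Riemannian submersion whose fibres are the orbits of the based loop group. The action is therefore PF, and its orbits are the preimages of the $H$-orbits in $K\times W$ (\cite{T2}, \cite{TT}).

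We call a PF action {\em essential} if the spaces $\nu_x$ span a dense subspace. This is no restriction for the study of orbits.

\begin{lemma}\label{essential}
Let $V_1$ be the closed span of all $\nu_x$ and $V_0=V_1^\perp$. The stabilizer $G_1$ of $V_1$ is connected, its action on $V_1$ is PF and essential, and the $G$-orbits are the products of the $G_1$-orbits with $V_0$.
\end{lemma}

\begin{proof}
$V_0$ and $V_1$ are submodules. Constant fields with values in $V_0$ are tangent to all orbits, and hence their flows preserve them. Thus $G\to V/V_1\cong V_0$ is a principal $G_1$-bundle over a contractible base. The assertions follow.
\end{proof}

\begin{theorem}\label{main}
For every essential isometric PF action of a connected Hilbert Lie group $G$ on $V$ there are $K,W,H$ as above and an isometry
\[
V\cong L^2([0,1],\fk)\times W
\]
which identifies $G$ with the group of transformations induced by $P(K,H)$.
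\end{theorem}

The proof occupies sections 3 to 6, where the action is assumed to be essential.

\section{Focal points and drifts}

We begin with a uniform version of the Fredholm property.

\begin{lemma}\label{uniform}
(i) There is a compact set $Q\subset V$ such that for each $x\in V$ there are $g\in G$ and $q\in Q$ with $|(\Ad_gY)(q)|\le|Y(x)|$ for all $Y\in\g$.

(ii) There are $\epsilon>0$ and $n_0$ such that, for each $x\in V$, every subspace of $\g$ on which $|Y(x)|\le\epsilon\|A_Y\|$ has dimension at most $n_0$.
\end{lemma}

\begin{proof}
Let $C$ be the closed convex hull of $O=G\cdot0$. We claim that the distance from $O$ is bounded on $C$. Otherwise there are points $d_nv_n\in C$ with nearest point $0\in O$, where $d_n\to\infty$ and the unit vectors $v_n\in\nu_0$ converge to some $v$. For $x\in O$ we have $\la x,v_n\ra\le|x|^2/2d_n$. Hence $\la\cdot,v\ra\le0$ on $O$ and on $C$, contradicting $\la v_n,v\ra\to1$.

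Thus $C\subset G\cdot Q$ for a closed ball $Q\subset\nu_0$. The nearest point projection onto $C$ is equivariant and does not increase distances, which gives (i). By the Fredholm property (ii) holds uniformly near each point. So it holds on $Q$, and by (i) everywhere.
\end{proof}

In particular isotropy algebras have dimension at most $n_0$. Since the index of the orbit maps is constant, $\dim\nu_x$ is bounded as well.

Let $\cB_0$ be the convex hull of the vectors $Lv$, where $v$ is a unit normal vector at some point and $L$ is a contraction commuting with all $A_X$. Let $\cB$ be its closure. We denote singular values by $s_n$.

\begin{lemma}\label{weyl}
There is a constant $c_0$ with the following property. For each $v\in\cB_0$ there is a compact operator $T$ on $V$ such that
\[
\sum_{n\le N}s_n(T)\le c_0(1+\log N)\quad\text{for all }N
\]
and $\{A_Yv+Tb_Y\mid\|A_Y\|\le1\}$ is precompact.
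\end{lemma}

\begin{proof}
Both properties pass to $Lv$ and to convex combinations. So let $v\in\nu_x$ be a unit vector. The shape operator $S$, which maps $Y(x)$ to the tangential part of $-A_Yv$, is self-adjoint. We extend it by zero on $\nu_x$.

Suppose that $y=Y(x)$ lies in the spectral subspace of $S$ for the set $\{\lambda\mid|\lambda^{-1}-t|\le\epsilon\}$, and that $A_Yv$ is tangential. Then
\[
|Y(x+tv)|=|y-tSy|\le\epsilon|Sy|\le\epsilon\|A_Y\|.
\]
Hence this spectral subspace has dimension at most $n_1=n_0+\max\dim\nu_x$, for every $t\in\R$. Let $P$ be the projection onto the sum of $\nu_x$ and the subspace for $t=0$, and put $T=(1-P)S$. Then $s_n(T)\le2n_1/\epsilon n$, and $A_Yv+Tb_Y=PA_Yv-TA_Yx$.
\end{proof}

Since the action is essential, {\em $Y\mapsto A_Yv$ is a compact operator $\g\to V$ for every $v\in V$}. Moreover $Y\mapsto A_Y$ is injective, because a constant field in $\g$ is orthogonal to all normal spaces.

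The {\em drift} $\xi_X$ of $X\in\g$ is the projection of $b_X$ to $\ker A_X$. By the mean ergodic theorem $e^{tX}\cdot0=t\xi_X+o(t)$. For $U_t=e^{tA_X}$ and $Y_t=e^{t\ad X}Y$ we have
\begin{equation}\label{conj}
A_{Y_t}=U_tA_YU_t^{-1},\qquad
b_{Y_t}=U_t\big(b_Y+A_Y(e^{-tX}\cdot0)\big)=-tU_tA_Y\xi_X+o(t).
\end{equation}

\begin{lemma}\label{local}
(i) $A_Y\xi_X\perp\ker A_X$ for all $X,Y\in\g$.

(ii) If $A_X$ vanishes on a submodule $V'$, then the $V'$-component of $b_X$ is annihilated by all $A_Y$.
\end{lemma}

\begin{proof}
For $v\in\nu_x$ the function $\la b_{Y_t},v\ra=-\la A_{Y_t}x,v\ra$ is bounded. So $U_tA_Y\xi_X\to0$ weakly by (\ref{conj}), which gives (i). In (ii), $b_X$ and $\xi_X$ have the same $V'$-component, and $A_Y\xi_X\perp V'$ by (i).
\end{proof}

By (\ref{conj}), $e^{t\ad X}$ grows at most linearly. The Fourier integral therefore defines $\varphi(i\ad X)$ for smooth $\varphi$, extending the polynomial calculus continuously. Spectral supports add under brackets, and $A_Y$ shifts the spectrum of $iA_X$ by the spectral support of $Y$. Since $\|A_{Y_t}\|$ is constant, $\ad X$ has no nontrivial Jordan blocks and no nonzero real eigenvalues.

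We call $v\in V$ {\em tame} if $v\in r\cB$ for some $r$, and $Y\in\g_\C$ tame if the real and imaginary parts of $b_Y$ are tame. The set $\cB$ is closed, convex, symmetric and invariant under the linear parts of $G$. Since $A_Y$ is the integral of $e^{tA_Y}$ against a finite real measure, it preserves tameness. Hence the tame elements form a subalgebra. If $X\in\g$ and $Y\in\g_\C$ are tame, then so are $\xi_X$ and, by (\ref{conj}), $\varphi(i\ad X)Y$. Tame vectors are dense in every submodule, because $\cB$ is invariant under the projection onto it.

\begin{theorem}\label{mult}
Let $X\in\g$ with $\xi_X\in r\cB$. Let $m$ be the multiplicity function of the absolutely continuous part of $iA_X$ on the closure of $\{A_Y\xi_X\mid Y\in\g_\C\}$. Then $\int_\R m\le c_1r$, where $c_1$ depends only on the action.
\end{theorem}

\begin{proof}
By scaling assume $\|A_X\|<\pi$. Choose finitely many nonzero vectors $w_j$ in the given space which generate orthogonal cyclic subspaces and have spectral measures $1_{\{m\ge j\}}d\theta/2\pi$. Then
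\begin{equation}\label{bessel}
\sum_j\sum_{t\in\mathbb Z}|\la u,U_tw_j\ra|^2\le|u|^2\qquad(u\in V_\C),
\end{equation}
and we have to bound $\sigma=\sum|w_j|^2$.

Choose $Y_j\in\g_\C$ with $|A_{Y_j}\xi_X-w_j|\le|w_j|/8$, and then $v\in r\cB_0$ with $\|A_{Y_j}\|\,|v-\xi_X|\le|w_j|/8$. Put $Y_{j,t}=e^{t\ad X}Y_j$. As $U_t$ fixes $\xi_X$, we have $|A_{Y_{j,t}}v-U_tw_j|\le|w_j|/4$. Let $T$ belong to $v$ by Lemma \ref{weyl}, with constant $c_0r$. There is a finite dimensional space $F$ which lies within $|w_j|/8$ of $A_{Y_{j,t}}v+Tb_{Y_{j,t}}$ for all $j,t$. By (\ref{conj}), $|b_{Y_{j,t}}|\le2t|w_j|$ for $t\ge t_0$.

Let $N(l)$ be the number of singular values of $T$ exceeding $1/16l$. Let $P$ be the projection onto the span of $F$ and the corresponding eigenvectors of $TT^*$. For $t_0\le t\le l$ the above estimates give $|(1-P)U_tw_j|\le|w_j|/2$. By (\ref{bessel}),
\[
\dim F+N(l)\ge\sum_j\sum_{t_0\le t\le l}|PU_tw_j|^2\ge\tfrac34\sigma(l-t_0).
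\]
Hence $\liminf ns_n(T)\ge3\sigma/64$, and therefore $3\sigma/64\le c_0r$.
\end{proof}

\section{Currents}

Let $e,h,f$ be the standard basis of $\mathfrak{sl}_2(\C)$ and $\R_+=(0,\infty)$. Functions in this section are real valued. A {\em current} is a continuous homomorphism
\[
\mathfrak{sl}_2(\C)\otimes C_c^\infty(\R_+)\to\g_\C,\qquad x\otimes\varphi\mapsto x(\varphi),
\]
with tame values and $f(\varphi)=e(\varphi)^*$. Its support is that of the distribution $e(\cdot)$. We first construct currents and then determine their drifts.

We shall use the following fact.
\begin{equation}\label{KS}
\text{If $A_a$ is nilpotent and $[[a,a^*],a]=0$, then $a=0$.}
\end{equation}
Indeed, by the Kleinecke-Shirokov theorem the self-adjoint operator $[A_a,A_a^*]$ is quasinilpotent, so $A_a$ is normal.

An {\em abelian inner ideal} of a Lie algebra $L$ is a subspace $B$ with $[B,B]=0$ and $[B,[B,L]]\subset B$.

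\begin{lemma}\label{jordan}
Let $\fz\subset\g$ be a closed subalgebra and $B$ a closed abelian inner ideal of $\fz_\C$ whose elements have nilpotent linear parts. Each tame $a\in B\setminus\{0\}$ gives rise to a nonzero current in $\fz_\C$. If its support is finite, then $[a,a^*]$ is a real linear combination of the middle elements of tame $\mathfrak{sl}_2$-triples $(e',h',e'^*)$ in $\fz_\C$.
\end{lemma}

\begin{proof}
Let $D=\frac12\ad[a,a^*]$ and $a_n=D^na\in B$. The product $[[x,y^*],z]$ makes $B$ a Jordan triple system, and such systems are power associative (\cite{F}, \cite{L}). This means $[[a_l,a_m^*],a_n]=2a_{l+m+n+1}$. Therefore
\[
D[a_l,a_m^*]=[a_{l+1},a_m^*]-[a_l,a_{m+1}^*]
\]
commutes with $a$ and $a^*$. So it is annihilated by $D$, and it vanishes because $D$ has no nontrivial Jordan blocks. For polynomials, and then for smooth functions, we obtain
\begin{equation}\label{calc}
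\begin{split}
[\varphi(D)a,(\psi(D)a)^*]&=[(\varphi\psi)(D)a,a^*],\\
[[\varphi(D)a,a^*],\psi(D)a]&=2D(\varphi\psi)(D)a.
\end{split}
\end{equation}
With $s$ the real variable, $e(\varphi)=(\varphi/\sqrt{|s|})(D)a$ and $h(\varphi)=[(\varphi/s)(D)a,a^*]$ thus define a current.

On the negative half line the same formulas define a homomorphism with $f(\varphi)=-e(\varphi)^*$. If $\chi=1$ on $\supp\varphi$, then $e(\chi)+f(\chi)\in\fz$ acts on $h(\varphi)-e(\varphi)+f(\varphi)$ with the real eigenvalue $2$. So this element vanishes, and applying $\ad h(\chi)$ twice gives $e(\varphi)=0$. Hence the spectral support of $a$ for $D$ lies in $[0,\infty)$.

If the support of the current is finite or empty, then $a$ is a finite sum of eigenvectors $\varphi_s(D)a$, where $\varphi_s$ is a bump function at the eigenvalue $s$. The term for $s=0$ vanishes by (\ref{calc}) and (\ref{KS}). So the support is not empty, $[a,a^*]=\sum s\,h(\varphi_s)$, and each $(e(\varphi_s),h(\varphi_s),f(\varphi_s))$ is an $\mathfrak{sl}_2$-triple.
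\end{proof}

Now fix a current and write $\hat x(\varphi)=A_{x(\varphi)}$. The average of the conjugates of $h(\chi)$ by $\exp(\pm(e-f)(\psi))$ is $h(\chi\cos2\psi)$. Hence $\|\hat h(\varphi)\|\le\|\hat h(\chi)\|\sup|\varphi|$ if $\chi=1$ on $\supp\varphi$. Taking brackets gives similar bounds for $\hat e$ and $\hat f$.

The representation therefore extends to bounded Borel functions with compact support. Its values lie in the weak closure $\fl$ of $\{A_Y\mid Y\in\g_\C\}$, which is a Lie algebra. For relatively compact Borel sets $F$ let $\fs(F)$ be the span of the $\hat x(1_F)$, and put
\[
\sigma_F=\exp\tfrac\pi2(\hat e-\hat f)(1_F).
\]
This operator is a strong limit of linear parts of $G$. So it preserves $\cB$ and normalizes $\fl$.

Fix an open interval $J$ with compact closure in $\R_+$. The joint spectral values of the commuting operators $\hat h(\varphi)$, $\varphi\in C_0(J)$, are measures on $J$, which we call {\em weights}. Each $\hat h(1_F)$ has integral spectrum, bounded independently of $F\subset J$. Hence there is an $n$ such that almost every weight is an integral combination of at most $n$ Dirac measures.

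\begin{lemma}\label{drift}
There are a finite measure $\kappa$ on $J$, a linear isometry $\xi:L^2(\kappa)\to V$ and a number $r$ such that for all Borel sets $F\subset J$:
\begin{enumerate}
\item[(i)] The drift of $ih(\varphi)$ is $\xi(\varphi')$ for $\varphi\in C_c^\infty(J)$.
\item[(ii)] $\xi(\psi)$ is annihilated by all $\hat h(\varphi)$, and by $\fs(F)$ if $\psi=0$ on $F$. The vector $\xi(1_F\psi)$ is the component of $\xi(\psi)$ orthogonal to the kernel of $\fs(F)$.
\item[(iii)] $\xi(\psi)\in r\cB$ if $|\psi|\le1$.
\item[(iv)] The vectors in $\fl\,\xi(1_F)$ involve only weights whose support meets $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\beta(\varphi)$ be the drift of $ih(\varphi)$. If $[X,Z]=0$, then $A_Zb_X=A_Xb_Z$, and hence $A_Z\xi_X=0$. So $\beta(\varphi)$ is the projection of $b_{ih(\varphi)}$ to the joint kernel of all $\hat h(\psi)$. In particular it is linear in $\varphi$. It is also annihilated by $\hat x(\psi)$ if $\psi$ and $\varphi$ have disjoint supports.

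By a partition of unity, $\beta(\varphi)$ is therefore annihilated by all products $\hat x(\psi_1)\hat y(\psi_2)$ with disjoint supports. The vectors with this property form a module for the current. The cocycle has no component in its trivial part, because the current algebra is perfect. On the remaining part $M$, the projections onto $(\ker\fs(F))^\perp$ form a spectral measure on $\R_+$ commuting with the current. Thus $M$ is a direct integral over $\R_+$ of $\mathfrak{sl}_2$-modules without invariant vectors, on which $x(\varphi)$ acts as $\varphi x$.

Let $\gamma(\varphi)$ be the component of $ib_{e(\varphi)}$ in the $2$-eigenspace of $h$ in $M$. The cocycle identities for $[h(\psi),e(\varphi)]=2e(\psi\varphi)$ and $[e(\varphi),e(\psi)]=0$ give
\[
\gamma(\psi\varphi)-\psi\gamma(\varphi)=-\tfrac12\varphi\,e\beta(\psi),\qquad
\varphi\,e\gamma(\psi)=\psi\,e\gamma(\varphi).
\]
Since $e$ is injective on the kernel of $h$ in $M$, the first equation shows that $\beta$ is a derivation. Choose $\psi_0\in C_c^\infty(\R_+)$ with $\psi_0(s)=s$ near $\bar J$. Put $\xi(\psi)=1_J\psi\beta(\psi_0)$ and $\kappa(F)=|\xi(1_F)|^2$. Then (ii) is clear, and (i) follows by polynomial approximation.

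The second equation gives $e\gamma(\psi\varphi)=\psi\,e\gamma(\varphi)$, whence $e^2\beta(\psi)=0$. So $\beta$ takes values in the three dimensional isotypic component, and
\[
\sigma_F\xi(\psi)=\xi(\psi)-2\xi(1_F\psi),\qquad 2\xi(1)=\beta(\psi_0)-\sigma_J\beta(\psi_0).
\]
As $\beta(\psi_0)$ is tame, (iii) holds for functions with values $\pm1$, and then in general by convexity.

By Lemma \ref{local}, the weights occurring in $\fl\,\xi(\varphi')$ meet $\supp\varphi$. Since $\sigma_F$ preserves the supports of weights, the same is true for $\fl\,\xi(1_F\varphi')$. Hence the weights in $\fl\,\xi(1_F)$ meet any given open set containing $F$. This proves (iv) for compact $F$, and by inner regularity for all $F$.
\end{proof}

Let $V_f$ be the largest submodule on which the $A_X$ generate a finite von Neumann algebra of type I. Equivalently, it is the largest submodule which is a direct integral of finite dimensional representations.

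\begin{theorem}\label{fibres}
If $\kappa$ is absolutely continuous on $F$, then $\xi(1_F)\in V_f$.
\end{theorem}

\begin{proof}
{\em Step 1: a bound for multiplicities.} Let $\Omega\subset J$ be a finite union of intervals. Let $Q_\Omega$ be the spectral projection onto the weights $\lambda$ whose support meets $\Omega$ in exactly one point $s(\lambda)$. Functions on $\Omega$ act on its range through $s(\lambda)$. By Lemma \ref{drift} (iv),
\begin{equation}\label{module}
Q_\Omega Y\xi(\psi)=\psi\cdot Q_\Omega Y\xi(1_\Omega)
\end{equation}
for $Y\in\fl$ and bounded $\psi$ vanishing off $\Omega$. Let $H_\Omega$ be the closure of $Q_\Omega\fl\,\xi(1_\Omega)$. Like the closure of each $\fl\,\xi(\psi)$, it is invariant under the $\hat h(\varphi)$ and hence under all spectral projections for the weights. Let $d_\Omega(s)$ be the multiplicity function of its absolutely continuous part as a module over $\Omega$.

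Let $\varphi$ be smooth, supported in the interior of $\Omega$, with $|\varphi'|\le1$. The closure of $\fl\,\xi(\varphi')$ contains $\varphi'H_\Omega$ by (\ref{module}). On this space $\hat h(\varphi)$ acts by nonzero integral multiples of $\varphi(s)$. Theorem \ref{mult} for $X=ih(\varphi)$ and the change of variables formula give $\int|\varphi'|\,d_\Omega\le c_1r$. Letting $|\varphi'|\to1$ almost everywhere, we obtain
\begin{equation}\label{dbound}
\int_\Omega d_\Omega\le c_1r .
\end{equation}

{\em Step 2: separating the points of a weight.} For $I\subset\Omega$ we have $1_IH_\Omega=Q_\Omega H_I$, which is a direct summand of $H_I$. Divide $J$ into the dyadic intervals $I$ of some generation. Each $H_I$ splits according to the set of other intervals met by the weight, and this set has fewer than $n$ elements. Form $\Omega$ by selecting each interval independently with probability $1/2$. A given summand of $H_I$ is then contained in $H_\Omega$ with probability at least $2^{-n}$. Taking expectations in (\ref{dbound}) gives
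\[
\sum_I\int_Id_I\le2^nc_1r .
\]
As $I$ shrinks to $s$, the integers $d_I(s)$ increase. So for almost every $s$ they are eventually equal to a finite number $d(s)$.

Fix a dyadic interval $I$ and a Borel set $E\subset I$ on which $\kappa$ is equivalent to Lebesgue measure and $d_I=d$. Countably many such sets carry the absolutely continuous part of $\kappa$, so it suffices to show $\xi(1_E)\in V_f$.

For $F\subset E$ and dyadic $I'\subset I$, the modules $1_{F\cap I'}H_I\subset1_{F\cap I'}H_{I'}$ are absolutely continuous by (\ref{module}). They have the same finite multiplicity and hence coincide. Let $P_l$ project onto the weights whose support points lie in distinct intervals of generation $l$. Summing over the intervals $I'\subset I$ of this generation, we see that
\[
P_lY\xi(1_F)=\sum_{I'}P_lQ_{I'}Y\xi(1_{F\cap I'})
\]
lies in the range of $Q_I$. Since $P_l\to1$ strongly, so does $Y\xi(1_F)$. Thus the weights in $\fl\,\xi(1_F)$ meet $I$ in just one point, and this point lies in $F$.

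{\em Step 3: the fibres.} Let $F,F'\subset E$ be disjoint. The space $\fl\,\xi(1_F)$ is invariant under $\fs(F')$, and $\hat h(1_{F'})$ vanishes on it by Step 2. So $\fs(F')$ vanishes on it, and $[\fs(F'),\fl]$ annihilates $\xi(1_F)$. By complete reducibility $\fl$ is the sum of $[\fs(F'),\fl]$ and the centralizer of $\fs(F')$. Hence the subalgebra generated by $[\fs(F'),\fl]$ is an ideal. This ideal contains $\fs(F')$ and annihilates the whole submodule $V_F$ generated by $\xi(1_F)$. Lemma \ref{drift} (ii) now shows that $V_F\perp V_{F'}$ and $V_{F\cup F'}=V_F\oplus V_{F'}$.

Consequently $V_E$ is a direct integral over $E$ of bounded orthogonal representations of $\g$ with cyclic vectors $\xi_s$. By Step 2 and (\ref{module}), $\dim\g\xi_s=d(s)<\infty$ almost everywhere. The set of $Y\in\g$ annihilating $\xi_s$ and $\g\xi_s$ therefore has finite codimension. It is an ideal, because for such $Y$ the vector
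\[
YZZ'\xi_s=[Y,Z]Z'\xi_s=[[Y,Z],Z']\xi_s
\]
lies in $\g\xi_s$ and is orthogonal to $\g\xi_s$. So this set is the kernel of the representation. The image is thus a finite dimensional compact Lie algebra, acting by bounded operators. Its irreducible constituents have bounded dimension for each $s$, and we conclude that $V_E\subset V_f$.
\end{proof}

\section{The linear part of the action}

\begin{theorem}\label{typeI}
$V=V_f$.
\end{theorem}

\begin{proof}
Let $N=V_f^\perp$. A finite dimensional semisimple subalgebra of $\g$ is compact and has a fixed point, so its dimension is at most $n_0$. In the subalgebra $b^{-1}(N)$ choose a maximal finite dimensional semisimple ideal, and let $\fz$ be the complementary ideal. Then $\fz$ has no nonzero finite dimensional semisimple ideal. The space $b(\fz)$ is closed and of finite codimension in $N$, and hence tame elements are dense in $\fz$.

{\em Step 1: currents in $\fz_\C$ have finite support.} Otherwise choose $J$ containing support points $s_0,\dots,s_{n_0}$. The drifts lie in $N$, so $\kappa$ is singular by Lemma \ref{drift} and Theorem \ref{fibres}. Hence there are $\varphi_j\in C_c^\infty(J)$ with disjoint supports and $\varphi_j=1$ near $s_j$, for which $|\xi(\varphi_j')|^2=\int\varphi_j'^2d\kappa$ is arbitrarily small. The fields $X_j=ih(\varphi_j)$ commute. If $x$ is the average of $\exp(\sum t_jX_j)\cdot0$ over a large cube, then $X_j(x)$ is close to $\xi(\varphi_j')$.

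On the other hand $X=\sum c_jX_j$ satisfies $[X,e(\psi)]=2ic_je(\psi)$ for $\psi$ supported near $s_j$. Thus $\|A_X\|\ge\max|c_j|$. This contradicts Lemma \ref{uniform} (ii).

{\em Step 2: $\fz$ is abelian.} Otherwise take a tame noncentral $X\in\fz$, and let $\theta>0$ be the spectral radius of $i\ad X$ on $\fz_\C$. There is a tame $y\in\fz_\C\setminus\{0\}$ with spectral support in $[0.9\,\theta,\theta]$. Then $(\ad y)^3=0$ on $\fz_\C$. In characteristic zero this implies that $(\ad y)^2\fz_\C$ is an abelian inner ideal \cite{Be}. Its closure $B$ has spectral support in $[0.8\,\theta,\theta]$. So $y$ and the elements of $B$ have nilpotent linear parts, and $[y,[y,y^*]]\in B$ is nonzero by (\ref{KS}). By Lemma \ref{jordan} and Step 1, $\fz_\C$ contains a tame $\mathfrak{sl}_2$-triple $(e',h',e'^*)$.

Commuting middle elements $h'$ of such triples generate a compact torus, which has a fixed point. So there is a maximal real space $\ft$ spanned by commuting elements of this kind. It acts on $\fz_\C$ with a finite symmetric set of weights. Let $\lambda$ be a vertex of their convex hull. If $\mu$ and $2\lambda+\mu$ are weights, then $\mu=-\lambda$. Hence the weight space $\fz_\lambda$ is an abelian inner ideal. Its elements have nilpotent linear parts, and the tame ones are dense.

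For tame $a\in\fz_\lambda\setminus\{0\}$, the triples constructed in Lemma \ref{jordan} have $e'\in\fz_\lambda$. Their middle elements commute with $\ft$ and so belong to $\ft$. Thus $[a,a^*]\in\ft$, and by polarization $[a',a^*]\in\ft_\C$ for tame $a'\in\fz_\lambda$. Now
\[
\lambda([a,a^*])a'=[[a,a^*],a']=[[a',a^*],a]=\lambda([a',a^*])a,
\]
and $\lambda([a,a^*])\ne0$ by (\ref{KS}). Therefore $\fz_\lambda=\C a$, and $a$ is extremal, that is, $[a,[a,\fz_\C]]\subset\C a$.

A complex Lie algebra generated by finitely many extremal elements is finite dimensional (\cite{CSUW}, Theorem 4.1). So finitely many conjugates of $a$ under inner automorphisms of $\fz$, together with their adjoints, generate a finite dimensional algebra. It is perfect and $*$-invariant, hence semisimple, and has dimension at most $n_0$. All these conjugates together therefore generate a finite dimensional semisimple ideal, a contradiction.

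{\em Step 3.} For $Z,Z'\in\fz$ we now have $A_Zb_{Z'}=A_{Z'}b_Z$. Hence $A_Z|_N$ is compact. The same identity shows that $b(\fz)$ projects to a space of dimension at most one in each nontrivial real isotypic component of $\fz$ in $N$. These components have finite dimension at least two, so there are only finitely many. Thus a subspace $\fz'\subset\fz$ of finite codimension has zero linear part on $N$. By Lemma \ref{local} (ii), $b(\fz')\subset V_f\cap N=0$. So $N$ is finite dimensional, and hence zero.
\end{proof}

We can now write $V$ as a direct integral of multiples of pairwise inequivalent finite dimensional irreducible representations. Let $V=V_c\oplus W$ be the decomposition into the continuous and the atomic part.

On a nontrivial isotypic component of $W$, the affine action of $\g$ factors through a compact Lie algebra of linear parts, by Lemma \ref{local} (ii). It has a fixed point, since there are no invariant vectors. So $b(\g)$ projects onto a proper finite dimensional subspace of this component. As $b$ is Fredholm, it follows that
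\begin{equation}\label{atoms}
W=W'\oplus W'',
\end{equation}
where $W'$ is finite dimensional, $G$ has a fixed point in $W'$, and $G$ acts on $W''$ by translations.

Write $V_c=\int_ZV_z\,d\mu(z)$, where $\mu$ is a probability measure without atoms and $V_z$ is a multiple of the irreducible representation $\rho_z$. From now on $V_E$ denotes the part over $E\subset Z$. On a subalgebra of countable dimension, the components $b_z$ of $b$ are cocycles for almost all $z$.

\begin{lemma}\label{capelli}
Let $E\subset Z$ and let $\fa\subset\g$ be a closed subspace such that the projection of $b(\fa)$ to $V_E$ has finite codimension. Then for almost all $z\in E$ the algebra $\rho_z(\g)$ is simple, $\rho_z$ is its adjoint representation, and $\rho_z(\fa)=\rho_z(\g)$.
\end{lemma}

\begin{proof}
Let $\g_0\subset\g$ be a dense subalgebra of countable dimension such that $\fa_0=\fa\cap\g_0$ is dense in $\fa$. We may assume that $d=\dim\rho_z(\fa)$ is constant on $E$. For $X_0,\dots,X_d\in\fa_0$ and $u_0,\dots,u_d$ in the complex enveloping algebra of $\g_0$, acting by the adjoint representation, put
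\[
Y=\sum_\sigma\operatorname{sgn}(\sigma)\,u_0X_{\sigma(0)}u_1X_{\sigma(1)}\cdots u_{d-1}X_{\sigma(d-1)}u_d\cdot X_{\sigma(d)} .
\]
Then $\rho_z(Y)=0$ on $E$. By Lemma \ref{local} (ii), for almost all $z\in E$ we have $b_z(Y)=0$ for all such $Y$. Fix such a $z$. Let $X_0,\dots,X_{d-1}$ map to a basis of $\rho_z(\fa)$, let $\rho_z(X_d)=0$, and compute $Y$ in $\rho_z(\g)\ltimes V_z$. Recall that an alternating expression of this kind in linearly independent arguments is nonzero for suitable endomorphisms $u_j$: for $u_j$ of rank one it becomes a determinant of linear functionals.

Suppose that a complex irreducible constituent $M$ of $\rho_z$ does not occur in the adjoint representation of $\rho_z(\g)$. Then $u_d$ can be chosen to vanish on $\rho_z(\g)$ and to be arbitrary on $M$. Only the terms with $\sigma(d)=d$ survive, and we get $b_z(X_d)=0$.

Otherwise $\rho_z(\g)$, being faithful on $M$, is simple, and $V_z=\rho_z(\g)\otimes T_z$ for a Hilbert space $T_z$. The $u_j$ then induce arbitrary endomorphisms of $\rho_z(\g)$, and we get $b_z(X_d)\in\rho_z(\fa)\otimes T_z$.

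Hence, wherever the assertion fails, there is a unit vector $n_z\in V_z$ such that $\la b_zX,n_z\ra$ is a linear function of $\rho_z(X)$ for $X\in\fa_0$. Suppose this happens on a set of positive measure. Choose $n_z$ measurably, and pass to a subset $E'$ of positive measure on which these linear functions and $\dim\rho_z$ are bounded. Then $X\mapsto\la b_zX,n_z\ra$ is a compact operator $\fa\to L^2(E')$, since all maps $X\mapsto A_Xv$ are compact. But its range has finite codimension, which is impossible.
\end{proof}

Thus $V_c$ is a sum of submodules $V_\fk=\int\fk\otimes T_z\,d\mu(z)$, indexed by isomorphism classes of compact simple Lie algebras. On $V_\fk$ the algebra $\g$ acts through surjective homomorphisms $\pi_z:\g\to\fk$ of uniformly bounded norm.

\section{Reconstruction of the interval}

We first make two normalizations. The unit vectors of $\g$ vanishing at some point of $Q$ form a compact set, and finite dimensional representations separate the points of $\g$. So there is a closed ideal $\g'$ of finite codimension containing none of these vectors. By Lemma \ref{uniform} (i), {\em no nonzero element of $\g'$ has a zero in $V$}. The spaces $\nu'_x=\g'(x)^\perp\supset\nu_x$ have a constant dimension $k$ and depend analytically on $x$.

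Let $S(x)\subset Z$ be the support of $\nu'_x$, defined up to null sets. These sets exhaust $Z$, and $\mu(S(x))$ is lower semicontinuous. An analytic curve in $V_c$ is analytic in almost every fibre. Hence $S(x)\supset S(x_0)\cup S(x_1)$ for almost every $x$ on the line through $x_0$ and $x_1$. The sets $\{x\mid\mu(S(x))>1-\delta\}$ are therefore open and dense. By Baire's theorem we may choose the origin so that {\em $S(0)=Z$}.

Fix $\fk$ with $V_\fk\ne0$, put $d=\dim\fk$, and let
\[
\fa=\fa_\fk=\{Y\in\g'\mid b_Y\in V_\fk\}.
\]
This is a subalgebra, and $b:\fa\to V_\fk$ is injective with closed range. The orthogonal complement $\nu$ of this range in $V_\fk$ is the projection of $\nu'_0$. It has dimension at most $k$ and full support.

An {\em arc} is a submodule $V_E\subset V_\fk$, together with an isometry $V_E\cong L^2([0,\ell],\fk)$ and surjective homomorphisms $p_\tau:\fa\to\fk$, $\tau\in[0,\ell]$, such that $\tau\mapsto p_\tau Y$ is of class $H^1$ and on $V_E$
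\[
A_Y=\ad p_\tau Y,\qquad b_Y=\frac d{d\tau}p_\tau Y\qquad(Y\in\fa).
\]

\begin{theorem}\label{arcs}
$V_\fk$ is an orthogonal sum of at most countably many arcs.
\end{theorem}

\begin{proof}
By Lemma \ref{capelli}, $\pi_z(\fa)=\fk$ almost everywhere. We identify points for which the kernels on $\fa$ agree, and add the corresponding spaces $T_z$. In this proof $(Z,\mu)$ denotes the resulting base of $V_\fk$. It has no atoms: over an atom, an ideal of finite codimension in $\fa$ would have zero linear part, and hence zero cocycle by Lemma \ref{local} (ii).

Fix $v\in\nu$ and $Y_0\in\fa$, and put
\[
w_z=\la\pi_zY_0,v_z\ra\in T_z,\qquad g(z)=\la b_zY_0,v_z\ra .
\]
Then $|w|\in L^2(\mu)$ and $g\in L^1(\mu)$. Fix a countable dense set $\mathcal D\subset\fa$ and a countable algebra generating the Borel sets of $Z$. Let $\mathcal Y$ be the span of the vectors $1_F\,\pi_zX\otimes w_z$, with $F$ in this algebra and $X\in\mathcal D$. Choose a subalgebra $\fa_0\subset\fa$ of countable dimension which contains $Y_0$ and $\mathcal D$ and satisfies $\mathcal Y\subset b(\fa_0)+\nu$.

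{\em Step 1: coordinates.} Make $R_z=\R\oplus T_z$ a commutative algebra by $T_z^2=0$. Then $\pi_z+b_z:\fa_0\to\fk\otimes R_z$ is a homomorphism. There is a multilinear polynomial $c$ which takes scalar values on $d\times d$ matrices over every commutative $\R$-algebra and does not vanish identically on real matrices \cite{R}. For $u_j$ in the enveloping algebra $U(\fa_0)$, the element $\Phi=c(u_1,u_2,\dots)$ therefore acts on $\fk\otimes R_z$ by a scalar $f(z)+df(z)$, with $f$ bounded and $|df|\in L^2$. Choose a sequence $\Phi_j$ of such elements spanning all of them, with scalars $f_j+df_j$.

Since $U(\fa_0)$ maps onto $\End\fk$, the functionals $x\mapsto c(u\,(\ad x)\,u',u_2,\dots)$ span $\fk^*$ at each $z$. In particular the values $f_j(z)$ determine $\ker\pi_z$. So we may regard $Z$ as a Borel subset of $\R^\infty$ with coordinates $f_j$. For a polynomial $P$, the vector $v$ is orthogonal to $b(P(\Phi_1,\Phi_2,\dots)\cdot Y_0)$. This says
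\begin{equation}\label{div}
\int\sum_j\partial_jP\,\la df_j,w\ra\,d\mu=-\int Pg\,d\mu .
\end{equation}
By approximation, (\ref{div}) holds for all $C^1$ functions of finitely many coordinates.

{\em Step 2: curves.} We use the stationary case of the superposition principle (\cite{AT}, Theorem 7.1). Let a Borel vector field on $\R^\infty$ have integrable components and zero divergence with respect to a probability measure, tested on smooth cylindrical functions. Then there is a probability measure on its coordinatewise absolutely continuous integral curves $[0,1]\to\R^\infty$ whose marginal at each time is the given measure.

Let $\mu_w$ be the restriction of $\mu$ to $\{w\ne0\}$, which we assume to be nonzero, and let $\zeta=(\la df_j,w\ra)_j$. Following Smirnov, we consider on $\R^\infty\times[0,1]$ the measure
\[
\mu_w\otimes\delta_0+\mu_w\otimes\delta_1+|g|\mu\otimes dr,
\]
with the vector field $(\zeta,0)$, $(-\zeta,0)$, $(0,-\operatorname{sgn}g)$ on the three parts. This field has zero divergence by (\ref{div}). An integral curve crosses $0<r<1$ with constant speed one, so its times at level $r=0$ form an interval.

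We obtain integral curves $z(t)$ of $\zeta$ whose occupation measures average to a positive multiple of $\mu_w$. Almost every curve spends no time in a prescribed $\mu_w$-null set, and countably many prescribed integrable functions are integrable along it. We consider only such curves. Fix one, and an interior time $t_0$ with $z(t_0)\in Z$. Below, $I$ is a sufficiently small compact interval around $t_0$.

{\em Step 3: homomorphisms.} For $y\in\fk\otimes T_z$ let $y\cdot w\in\fk$ be its contraction with $w_z$. By Step 1 there is a linear map $Y\mapsto\lambda(Y)$ from $\fa_0$ to $d$-tuples of linear combinations of coordinates, such that
\[
\lambda(Y)=\eta_z\pi_zY,\qquad d\lambda(Y)=\eta_zb_zY+(d\eta_z)\pi_zY .
\]
Here $\eta_z:\fk\to\R^d$ is bounded in $z$ and invertible at $z(t_0)$, and $|d\eta|\in L^2$. Choose $X_1,\dots,X_d\in\mathcal D$ with $\det(\lambda(X_j))\ne0$ at $z(t_0)$. This determinant is continuous along the curve, so $\eta^{-1}$ is bounded on $I$. Along the curve we thus have
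\[
\lambda(Y)'=\eta(b_zY\cdot w)+M\lambda(Y)
\]
with an integrable matrix function $M$. Let $\Psi'=M\Psi$, $\Psi(t_0)=1$, and put $p_tY=\Psi(t)^{-1}\lambda(Y)(z(t))$. With $\alpha_t=\Psi(t)^{-1}\eta_{z(t)}$ we get, for almost all $t$,
\begin{equation}\label{pt}
p_tY=\alpha_t\pi_{z(t)}Y,\qquad(p_tY)'=\alpha_t(b_{z(t)}Y\cdot w).
\end{equation}
The $p_t$ are surjective and uniformly bounded, so they extend to $\fa$. The bracket on $\R^d$ defined by $[p_tX_i,p_tX_j]_t=p_t[X_i,X_j]$ is absolutely continuous in $t$. Its derivative vanishes by (\ref{pt}) and the cocycle identity. We may therefore identify $\R^d$ with $\fk$ so that all $p_t$ are homomorphisms and the $\alpha_t$ are automorphisms.

{\em Step 4: the parameter.} Put $\Theta y(t)=\alpha_t(y_{z(t)}\cdot w)$. By (\ref{pt}) and $\mathcal Y\subset b(\fa_0)+\nu$, there is a constant $C$ with $|\int_I\Theta y\,dt|\le C|y|$ for $y\in\mathcal Y$. We may assume that $|p_tX-p_{t_0}X|\le\frac12|p_{t_0}X|$ for $t\in I$ and $X$ in the span of the $X_j$. Take $y=\psi\,\pi X\otimes w\in\mathcal Y$ with $\psi\ge0$ and pair with $p_{t_0}X$. This gives
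\[
\int_I\psi|w|^2\,dt\le C'\Big(\int\psi^2|w|^2d\mu\Big)^{1/2}.
\]
Hence the occupation measure of $z|_I$ is $\varrho\mu$, with $\varrho|w|\in L^2$. In particular $\Theta:V_\fk\to L^1(I,\fk)$ is well defined and bounded, and $(p_tY)'=\Theta b_Y$ for all $Y\in\fa$.

The kernels of the $p_t$ are distinct if $I$ is small. Otherwise $p_{t_2}=\alpha p_{t_1}$ for some $t_1<t_2$ and an automorphism $\alpha$ of $\fk$. It fixes a vector $x\ne0$. The functional $y\mapsto\la x,\int_{t_1}^{t_2}\Theta y\ra$ vanishes on $b(\fa)$. It is positive on $\pi X\otimes w$ if $X$ lies in the span of the $X_j$ and $p_{t_0}X=x$. So it defines a nonzero element of $\nu$ supported in $z(I)$. This is impossible for small $I$, since $\dim\nu<\infty$ and $\mu$ has no atoms.

Now reparametrize by $d\tau=\varrho|w|^2dt$. The total length is $\ell=\int\varrho^2|w|^2d\mu<\infty$. The map $Ry=(\Theta y)\,dt/d\tau$ satisfies
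\[
\int_0^\ell|Ry|^2d\tau=\int_{\{\varrho>0\}}\frac{|y\cdot w|^2}{|w|^2}\,d\mu .
\]
Since the curve is injective off a null set, $R$ is a coisometry onto $L^2([0,\ell],\fk)$. It carries $A_Y$ to $\ad p_\tau Y$ and $b_Y$ to the derivative of $p_\tau Y$.

Let $E$ be the set of $z$ for which $\ker\pi_z$ is one of the $\ker p_\tau$. Then $R$ vanishes on $V_E^\perp$. If $b_Y\in V_E\cap\ker R$, then $p_\tau Y$ is constant. If this constant is zero, then $b_Y=0$ by Lemma \ref{local} (ii). So $V_E\cap\ker R$ is a finite dimensional $L^\infty(Z)$-module, and hence zero. Thus $V_E$ is an arc.

{\em Step 5: exhaustion.} Let $F\subset Z$ have positive measure. As $\nu$ has full support, we can choose $v,Y_0$ with $\mu_w(F)>0$. Then some curve spends positive time in $F$, and we can take for $t_0$ a density point of these times. The resulting arc meets $F$ in positive measure. So countably many arcs cover $Z$ up to a null set. On each of them, the parameters whose kernel occurs on an earlier arc form a closed set. The closures of the complementary intervals give the desired arcs.
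\end{proof}

The theorem shows that $V_\fk$ is multiplicity free over $\fa$. So no points were in fact identified at the beginning of the proof, and every $X\in\g$ acts on an arc by $\ad X(\tau)$ for a bounded measurable function $X(\tau)\in\fk$.

To assemble the arcs we need two lemmas. For a finite disjoint union $I$ of compact intervals, $H^1_0(I,\fk)$ consists of the $H^1$ functions vanishing at all end points.

\begin{lemma}\label{cofinite}
A closed subalgebra of finite codimension in $H^1(I,\fk)$ contains $H^1_0(I',\fk)$ for some finite subdivision $I'$ of $I$.
\end{lemma}

\begin{proof}
Let $\lambda$ be a functional vanishing on the subalgebra. The kernel of the action of the subalgebra on the quotient space has finite codimension, so the form $\lambda([\cdot,\cdot])$ has finite rank. Since $C_c^\infty(U,\fk)$ is perfect for each open $U$, the support of $\lambda$ is finite. Being continuous on $H^1$, $\lambda$ is a combination of point evaluations.
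\end{proof}

\begin{lemma}\label{homotopy}
Let $K$ be the simply connected group of $\fk$. Let $\fh\subset\fk^m\oplus\fk^m$ be a subalgebra of dimension at least $md-k$ which contains no nonzero pair $(X,\Ad_gX)$, $g\in K^m$.

(i) $\fh$ has at least $m-k(d+1)$ ideals isomorphic to $\fk$.

(ii) If $m=1$ and $\operatorname{rank}\fk>4k+64$, then $\fh$ has an ideal isomorphic to $\fk$.
\end{lemma}

\begin{proof}
The hypothesis is open in $\fh$. After perturbing the center of $\fh$ within the torus it generates, we may assume that $\fh$ belongs to a compact connected group $H$. This group acts almost freely on $K^m$. The Borel construction $\mathcal E$ is simply connected, has the rational cohomology of an orbifold of dimension at most $k$, and has finite dimensional rational homotopy. By the theorem of Friedlander and Halperin (\cite{FHT}, \S32), $\pi_*(\mathcal E)\otimes\mathbb Q$ has dimension at most $k$ and vanishes in degrees $\ge2k$.

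By the homotopy sequence of $H\to K^m\to\mathcal E$, the center of $\fh$ has dimension at most $k$, and $\fh$ has at most $m+k$ simple ideals. Each of them embeds in $\fk$. If $n$ of them are isomorphic to $\fk$, then $md-k\le k+n+(m+k)(d-1)$. This is (i).

For (ii) put $D=2k+32$. The homotopy sequence shows that $\fh$ and $\fk$ have the same degrees $\ge D$ of basic invariants, with multiplicities. The degree $D$ occurs exactly once for $\fk$. Any simple algebra with a degree $\ge D$ is classical and has the degree $D$. So all these degrees belong to one simple ideal of $\fh$. The degrees of the classical series are
\[
2,3,\dots,l+1;\qquad 2,4,\dots,2l;\qquad 2,4,\dots,2l-2,\ l .
\]
As $\operatorname{rank}\fk>2D$, comparison shows that this ideal has dimension $d$. Since it embeds in $\fk$, it is isomorphic to $\fk$.
\end{proof}

\begin{theorem}\label{graph}
Only finitely many $V_\fk$ are nonzero. For each of them there are a finite union $I_\fk$ of compact intervals and an isometry $V_\fk\cong L^2(I_\fk,\fk)$ under which $\fa_\fk$ becomes a closed subalgebra of finite codimension in $H^1(I_\fk,\fk)$, acting by $Y(u)=[Y,u]+Y'$.
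\end{theorem}

\begin{proof}
Enumerate the arcs. Let $\fa_n\subset\fa$ consist of the $Y$ for which $b_Y$ lies in the sum of the first $n$ arcs. It embeds with finite codimension in the $H^1$ functions on these arcs. By Lemma \ref{cofinite} we can subdivide them into $m$ pieces so that $\fa_n$ consists of all $H^1$ functions whose $2m$ boundary values lie in a subalgebra $\fh\subset\fk^m\oplus\fk^m$.

This subalgebra satisfies the hypothesis of Lemma \ref{homotopy}. Indeed, a pair $(X,\Ad_gX)\in\fh$ and a path $g(\tau)$ from $1$ to $g$ give an element $\Ad_{g(\tau)}X$ of $\fa_n$ which vanishes at $u=g'g^{-1}$, so $X=0$. The number $md-\dim\fh$ is then the codimension of $b(\fa_n)$ in the sum of the arcs, which is at most $k$.

Say that an ideal of $\fh$ acts at an end if its projection there is nonzero. If an ideal isomorphic to $\fk$ acts at an end, then its complementary ideal does not. It acts at two ends at least. For otherwise $b(\fa)$ would contain the $L^2$ space of a whole piece, whereas $\nu$ has full support. By Lemma \ref{homotopy} (i), at least $m-3k(d+1)$ of these ideals act at exactly two ends.

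We glue each such pair of ends by the automorphism of $\fk$ which the ideal defines. No closed chain of pieces arises. For its monodromy would have a fixed vector, and the corresponding locally constant function would be an element of $\fa$ vanishing at the origin. So the pieces form at most $3k(d+1)$ chains.

The same argument applies to the subalgebra belonging to a single piece. In that case $\fh$ can have no ideal isomorphic to $\fk$. Hence $\operatorname{rank}\fk\le4k+64$ by Lemma \ref{homotopy} (ii), which proves the first assertion.

The algebra $\fa_n$ contains all $H^1_0$ functions on each chain. Applying $\|A_Y\|\le C|b_Y|$ to a tent function bounds the lengths of the chains independently of $n$. So the total length $L$ of all arcs is finite.

The two ends created by a subdivision point can be glued only to each other. We undo the subdivision and cut open any closed chain so obtained. The first $n$ arcs are then laid side by side in $[0,L]$, each with an orientation and an automorphism of $\fk$, in such a way that all elements of $\fa_n$ are of class $H^1$ away from a bounded number of break points.

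Pass to a subsequence along which the break points, and the position, orientation and automorphism of each arc, converge. The limiting intervals have disjoint interiors and fill $[0,L]$ up to a null set. A fixed $Y\in\bigcup\fa_n$ gives a sequence of functions which is bounded in $H^1$ away from the break points. Its limit is therefore piecewise of class $H^1$, and has derivative $b_Y$. Since $b(\fa)$ has finite codimension, $\bigcup\fa_n$ is dense in $\fa$. So the same holds for all $Y\in\fa$. We let $I_\fk$ be $[0,L]$, cut at the limiting break points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
After subdividing $I_\fk$, the algebra $\fa_\fk$ contains $\mathfrak i_\fk=H^1_0(I_\fk,\fk)$. By Lemma \ref{cofinite}, each finite dimensional continuous quotient of $\mathfrak i_\fk$ is a sum of copies of $\fk$, and is removed by a further subdivision. We show by descending induction on $\dim\fk$ that, after subdivision, {\em every} $X\in\g$ is of class $H^1$ on $I_\fk$, with derivative the $V_\fk$-component of $b_X$.

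The algebra $\mathfrak i_\fk$ acts trivially on $V_{\fk'}$ if $\fk'\not\cong\fk$ and $\dim\fk'\le\dim\fk$. If $\dim\fk'>\dim\fk$, it acts on $V_{\fk'}$ by locally constant functions, by induction. It acts on $W$ through a finite dimensional quotient by (\ref{atoms}). After subdivision it therefore acts trivially on $V_\fk^\perp$. For $X\in\g$ and $Y\in\mathfrak i_\fk$ we then have $A_Xb_Y-A_Yb_X\in V_\fk$, so $[X,Y]\in\fa_\fk$. Hence $[X(\tau),Y(\tau)]$ is of class $H^1$ with derivative $[X,Y']+[b_X,Y]$. Taking $Y$ constant on compact subintervals of the interior gives $X'=b_X$, as claimed.

An element of $\g$ which has zero boundary values on all $I_\fk$ and zero linear part on $W$ differs from an element of $\bigoplus\mathfrak i_\fk$ by a constant field. So it lies in $\bigoplus\mathfrak i_\fk$. This ideal therefore has finite codimension in $\g$, and consequently $\dim W<\infty$.

Rescale each interval to $[0,1]$, compensating by a change of the invariant metric on its Lie algebra. Let $K$ be the product of the corresponding simply connected groups, and replace $u$ by $-u$. Then $V=L^2([0,1],\fk)\times W$, where now $\fk$ is the Lie algebra of $K$. The algebra $\g$ contains $H^1_0([0,1],\fk)$, so it is the Lie algebra of $P(K,H)$ for a connected Lie subgroup $H\subset K\times K\times\Iso(W)$. By connectedness, $G$ is the group of transformations induced by $P(K,H)$.

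Finally, an isometry induced by $P(K,\bar H)$ is a pointwise limit of elements of $G$, and belongs to $G$ by properness. Only the constant central paths act trivially. So $H$ has finite index in the connected group $\bar H$, and $H=\bar H$.
\end{proof}

\section{Quotients and polar actions}

Petrunin (\cite{P}, Problem 3) asks whether a compact simply connected Riemannian manifold which is a quotient of Hilbert space by isometries must be a biquotient of a compact Lie group with a biinvariant metric. For PF actions of connected groups the answer is positive if the group is allowed a Euclidean factor.

\begin{corollary}
The orbit space of an isometric PF action of a connected Hilbert Lie group $G$ on $V$ is isometric to some $(K\times W)/H$. If it is compact, then $H$ acts on the Lie group $K\times W$ by left and right translations. If moreover $G$ acts freely, then $V/G$ is diffeomorphic to a biquotient of the compact group $K$.
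\end{corollary}

\begin{proof}
The first assertion follows from Lemma \ref{essential} and Theorem \ref{main}. If $V/G$ is compact, then $W'=0$ in (\ref{atoms}), and $H$ acts transitively on $W$ by translations. So $(K\times W)/H=K/H_1$, where $H_1\subset K\times K$ is the kernel of this action.
\end{proof}

An action is polar if some affine subspace, called a section, meets all orbits, and always orthogonally. Its principal orbits are isoparametric, and the orbits meet a section in the orbits of the Coxeter group generated by the reflections in the focal hyperplanes (\cite{PT}, \cite{T1}). If a principal orbit is full, irreducible and infinite dimensional, then this is an affine Weyl group \cite{HL1}, so that the orbit space is compact.

\begin{corollary}\label{polar}
An essential polar PF action of a connected Hilbert Lie group with compact orbit space is the action of $P(K,H)$ on $L^2([0,1],\fk)$, where $H\subset K\times K$ acts hyperpolarly on $K$. In particular, every essential PF action of cohomogeneity one on an infinite dimensional Hilbert space comes in this way from an action of cohomogeneity one on a compact Lie group.
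\end{corollary}

\begin{proof}
As before, $G$ acts on $W$ by translations. The reflections in a section $\Sigma$ are induced by elements of $G$ with fixed points, and these act trivially on $W$. So the affine projection $\Sigma\to W$ is invariant under a cocompact group, and hence constant. Every normal vector is tangent to a section. Thus $W$ is orthogonal to all normal spaces, and $W=0$. Parallel transport maps the horizontal subspace $\Sigma$ onto a flat section for $H$.

An action of cohomogeneity one is polar. If it is essential and $\dim V=\infty$, its principal orbits are full and irreducible. So the first assertion applies.
\end{proof}

Hyperpolar actions on simple compact groups, including those of cohomogeneity one, were classified by Kollross \cite{K1}. He also showed that indecomposable hyperpolar actions of higher cohomogeneity on symmetric spaces of compact type are orbit equivalent to Hermann actions \cite{K2}. These are the actions which correspond to affine Kac-Moody symmetric spaces (\cite{HPTT}, \cite{H}, \cite{HG}). Corollary \ref{polar} is thus an analogue of Dadok's theorem for Hilbert space in every cohomogeneity.

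Our arguments use throughout that a Hilbert Lie group acts smoothly. We make no assertion about arbitrary groups of isometries, or about submanifolds which are not given as orbits of such an action.

\end{document}
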